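\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{thmLie}{Theorem \ref{thm_lie}}
\newtheorem*{thmTree}{Theorem \ref{thm_tree}}
\newtheorem*{thmMain}{Theorem \ref{thm_main}}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\newcommand{\m}{^{-1}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title{Almost invariant sets of irreducible lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a cocompact irreducible lattice in a product of compactly generated locally compact groups. We show that, apart from one explicit exception, its almost invariant sets over arbitrary subgroups come from the factors. The method also applies to non-uniform lattices of Lie groups. It proves Cornulier's conjecture that an irreducible lattice of higher rank has a fixed point in every CAT(0) cube complex on which it acts, whatever the dimension.
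\end{abstract}

\section{Introduction}

Scott and Swarup \cite{SS} have organised the almost invariant sets of a finitely presented group, over virtually polycyclic subgroups of a fixed length, into a canonical splitting. Guirardel and Levitt \cite{GL} have explained that this construction rests on a complete list of these sets. Under their standing assumptions, each of them is either dual to a curve in a quadratically hanging vertex, or \emph{based} on a JSJ tree, which means that it is a Boolean combination of half-trees. In this paper we look for such a list when no restriction is put on the subgroup.

If $\Gamma$ is the fundamental group of a closed manifold, a non-trivial almost invariant set over $H$ corresponds to a compact hypersurface which cuts the covering space with group $H$ into two non-compact parts. By work of Sageev, Gerasimov and Niblo--Roller \cite{Sa,Ge,NR98}, a finitely generated group has such a set, over some subgroup, exactly when it acts without fixed point on a CAT(0) cube complex. The complex may well be infinite-dimensional. A group with no such set is said to have \emph{property FW}.

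Kazhdan's property (T) implies FW. The natural test case beyond (T) is that of irreducible lattices in products, where one expects every almost invariant set to come from a factor. For actions on trees, results of this type are due to Shalom \cite{Sh} and Monod--Shalom \cite{MS}. They were extended to finite-dimensional cube complexes by Chatterji, Fern\'os and Iozzi \cite{CFI}, with an appendix by Caprace, and to median spaces of finite rank by Fioravanti \cite{Fi}.

Cornulier \cite{Co} conjectured that irreducible lattices in semisimple Lie groups of higher rank have property FW. He proved this when one factor has property (T), and for certain non-uniform lattices such as $\mathrm{SL}_2(\Z[\sqrt2])$. The remaining non-uniform lattices can be treated by combining \cite{Co} with the rigidity of their invariant random subgroups \cite{DGGHL}. To our knowledge the cocompact case has remained open, already in $\mathrm{PSL}_2(\R)\times\mathrm{PSL}_2(\R)$. We prove the conjecture in general.

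\begin{thmLie}
Let $G$ be a connected semisimple Lie group with finite centre, no compact factor, and real rank at least $2$. Then every irreducible lattice of $G$ has property FW.
\end{thmLie}

In particular, if the lattice is cocompact and torsion-free, every connected covering space of the associated locally symmetric manifold has at most one end. Moreover, the results of Cantat and Cornulier \cite{CC} on birational actions of groups with property FW now apply to all these lattices.

When the factors act on trees there are almost invariant sets, and we obtain a list of the same form as in \cite{GL}. It applies, for instance, to the simple groups of Burger and Mozes \cite{BM}.

\begin{thmTree}
For $i=1,\dots,n$, let $T_i$ be a locally finite tree with all valences at least $3$. Let $G_i\subset\Aut(T_i)$ be a closed, topologically simple subgroup acting cocompactly on $T_i$ and $2$-transitively on $\partial T_i$. Let $\Gamma$ be a cocompact irreducible lattice in $G_1\times\dots\times G_n$.

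Then every non-trivial almost invariant subset of $\Gamma$, over any subgroup, is based on one of the trees $T_i$.
\end{thmTree}

Both results follow from a statement in which the factors are arbitrary compactly generated groups. We write $p_i$ for the projection onto $G_i$. The word \emph{tame} covers all cocompact lattices, as well as irreducible lattices in products of simple Lie groups (see Subsection \ref{sec_lat}).

\begin{thmMain}
Let $\Gamma$ be a tame irreducible lattice in $G_1\times\dots\times G_n$, and suppose that $\Gamma$ has a non-trivial almost invariant subset over $H$. Let $L_i$ be the closure of $p_i(H)$. Then one of the following holds:
\begin{enumerate}
\item for some $i$, the group $L_i$ is open in $G_i$, and $H$ has finite index in $\Gamma\cap p_i\m(L_i)$;
\item the Schreier graph $H\bs\Gamma$ has uniformly linear growth and, for at least two values of $i$, the group $L_i$ has finite covolume in $G_i$ and admits a non-trivial continuous homomorphism to $\R$.
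\end{enumerate}
\end{thmMain}

In the first case, if $\Gamma$ is cocompact, the almost invariant set itself is pulled back from $G_i$ (Proposition \ref{prop_pull}). This gives superrigidity for cube complexes with no bound on the dimension (Corollary \ref{cor_cube}). The second case cannot be omitted: take a dense embedding of $\Z^2$ into each factor of $\R\times\R$ with discrete image in the product, and $H=\Z$.

\medskip

The proof of Theorem \ref{thm_main} has two steps, carried out in Sections \ref{sec_harm} and \ref{sec_sub}. Section \ref{sec_prel} fixes notation, and Section \ref{sec_app} contains the applications.

The first step turns an almost invariant set into a non-constant harmonic function on $H\bs G$ which is a sum of functions of one variable. An almost invariant set defines a cocycle with values in $\ell^2(H\bs\Gamma)$, and Shalom's theorem \cite{Sh} describes such cocycles up to limits of coboundaries. The difficulty is that our cocycle may be such a limit, as happens when $H\bs\Gamma$ is recurrent. Smoothing the characteristic function of the set then gives functions whose energy tends to $0$. If one rescales them to have energy $1$, their gradients escape to infinity and $H$ is lost. We rescale them instead so that the \emph{flux} through the cut is $1$. The energy may now blow up, but the gradients stay bounded and do not all vanish near the cut. The mixed second differences still tend to $0$ in $L^2$.

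The identity which controls these differences is a Bochner formula for products, of the kind underlying \cite{Sh}. The closest precedent that we know for using it with infinite energy is in K\"ahler geometry, where Napier and Ramachandran \cite{NR95} attach pluriharmonic functions to parabolic ends (see also \cite{DG}).

The second step is elementary. The function has bounded energy between any two levels at distance $1$, while the energy density in the direction of one factor is invariant under the others. This forces $H$ to be large in the sense of Theorem \ref{thm_main}.

\section{Preliminaries}\label{sec_prel}

\subsection{Almost invariant subsets}

Let $\Gamma$ be a finitely generated group, with word length $|\cdot|_\Gamma$, and let $H$ be a subgroup. We write $A+B$ for the symmetric difference of two sets. A subset of $\Gamma$ is \emph{$H$-finite} if finitely many cosets $H\gamma$ cover it. A subset $A$ is \emph{almost invariant over $H$} if $HA=A$ and $A+A\gamma$ is $H$-finite for all $\gamma\in\Gamma$. It is \emph{non-trivial} if neither $A$ nor its complement is $H$-finite. It is \emph{equivalent} to $A'$ if $A+A'$ is $H$-finite.

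We usually view $A$ as a subset of $X=H\bs\Gamma$, the vertex set of the Schreier graph. Since $|A+A\gamma|$ is then subadditive in $\gamma$, there is a constant $C$ with
\begin{equation}\label{eq_comm}
|A+A\gamma|\le C|\gamma|_\Gamma .
\end{equation}
We say that $X$ has \emph{uniformly linear growth} if, for some $C$, every ball of radius $r\ge1$ in $X$ has at most $Cr$ vertices.

Suppose that $\Gamma$ acts on a locally finite tree $T$, and let $o$ be a vertex. Following \cite{GL}, we say that $A$ is \emph{based on $T$} if $H$ is commensurable with the stabilizer of $o$, and $A$ is equivalent to $\{\gamma\mid\gamma o\in S\}$ for some finite Boolean combination $S$ of half-trees.

\subsection{Lattices}\label{sec_lat}

Throughout, $G=G_1\times\dots\times G_n$ with $n\ge2$, each $G_i$ is locally compact, second countable and compactly generated, and $\Gamma$ is a lattice in $G$. In particular each $G_i$ is unimodular. We normalize Haar measure so that $\Gamma\bs G$ has measure $1$. The lattice is \emph{irreducible} if $p_i(\Gamma)$ is dense in $G_i$ for every $i$.

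\begin{dfn}
The lattice $\Gamma$ is \emph{tame} if it is cocompact, or if it satisfies both of the following conditions:
\begin{itemize}
\item $\Gamma$ is finitely generated and \emph{undistorted}: its inclusion into $G$ is a quasi-isometric embedding for the word metrics;
\item the representation of $G$ on the space $L^2_0(\Gamma\bs G)$ of functions with mean zero has no almost invariant vectors.
\end{itemize}
\end{dfn}

A cocompact lattice is finitely generated and undistorted, so the first condition holds for all tame lattices.

Suppose that the $G_i$ are connected, non-compact, simple Lie groups with trivial centre. Then every irreducible lattice is tame. The first condition is the theorem of Lubotzky, Mozes and Raghunathan \cite{LMR} on irreducible lattices of rank at least $2$. The second holds for every lattice in a real Lie group \cite{BC}.

\subsection{Averaging and energy}

Choose an open, relatively compact, symmetric neighbourhood $V_i$ of $1$ which generates $G_i$, and put $V=\prod V_i$. Let $\nu_i$ be a symmetric probability measure on $G_i$ with a continuous, compactly supported density which is positive on the closure of $V_i^2$. We set $\mu_i=\nu_i*\nu_i$ and $\mu=\mu_1\otimes\dots\otimes\mu_n$. The density of $\mu$ is bounded away from $0$ on $V^2$.

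Given $H\subset\Gamma$, we put $\Omega=H\bs G$, with its Haar measure, and we identify functions on $\Omega$ with $H$-invariant functions on $G$. The group $G$ acts on functions by $(s\varphi)(x)=\varphi(xs)$. Define
\[
P_i\varphi=\int s\varphi\,d\mu_i(s),\qquad P=P_1\cdots P_n,\qquad \Delta=1-P .
\]
The operators $P_i$ commute. On $L^2(\Omega)$ they are self-adjoint and satisfy $0\le P_i\le1$. The \emph{energy} form is
\[
E(\varphi,\psi)=\frac12\int_\Omega\int_G\big(\varphi(xs)-\varphi(x)\big)\big(\psi(xs)-\psi(x)\big)\,d\mu(s)\,dx ,
\]
and $E(\varphi)=E(\varphi,\varphi)$. A function with energy $0$ is almost everywhere constant. If $E(\varphi)<\infty$, then $\Delta\varphi\in L^2(\Omega)$, and $E(\varphi,\psi)=\langle\Delta\varphi,\psi\rangle$ for all $\psi\in L^2(\Omega)$.

\subsection{The thick part}

This subsection is only needed for non-uniform lattices. Assume that $\Gamma$ is tame. Fix a compact neighbourhood $K$ of $1$ in $G$, with $\Gamma K=G$ if $\Gamma$ is cocompact. Let $\kappa$ be the characteristic function of $\Gamma K$.

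We equip $G$ with the left-invariant word metric $d$ defined by a compact symmetric generating set containing $K$ and $\supp\mu$, and we put $\rho(g)=d(\Gamma,g)$. Consider the random walk $g,gs_1,gs_1s_2,\dots$, with independent increments of law $\mu$. Let $\tau\ge0$ be the first time at which it lies in $\Gamma K$, and let $R(g)$ be the expectation of $\tau$. The functions $\kappa,\rho,R$ are $\Gamma$-invariant, and $\rho\le R+1$.

\begin{lem}\label{lem_thick}
The functions $R$ and $\rho$ belong to $L^2(\Gamma\bs G)$. Moreover, there is a constant $C$ such that $\|w\|_2^2\le C\big(E(w)+\|\kappa w\|_2^2\big)$ for all $w\in L^2(\Omega)$.
\end{lem}

\begin{proof}
If $\Gamma$ is cocompact, then $\kappa=1$ and $R=0$, so there is nothing to prove. Otherwise $P$ has norm $\lambda<1$ on $L_0^2(\Gamma\bs G)$, because $P\ge0$ and there are no almost invariant vectors. Let $a<1$ be the measure of $\{\kappa=0\}$ in $\Gamma\bs G$. A unit vector supported on this set has mean at most $\sqrt a$ in absolute value. The positive operator $P_*=(1-\kappa)P(1-\kappa)$ therefore has norm at most $\theta=\lambda+(1-\lambda)a<1$ on $L^2(\Gamma\bs G)$. The first assertion follows, since $R=\sum_{k\ge0}P_*^k(1-\kappa)$.

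For $w\in L^2(\Omega)$, put $\overline w(g)=\big(\sum_{x\in X}|w(xg)|^2\big)^{1/2}$. This function on $\Gamma\bs G$ has the same $L^2$-norm as $w$, and $\overline{P_*w}\le P_*\overline w$ by Minkowski's inequality. Thus $P_*$ has norm at most $\theta$ on $L^2(\Omega)$ as well. Writing $w'=(1-\kappa)w$, we get
\[
\sqrt{1-\theta}\,\|w'\|_2\le E(w')^{1/2}\le E(w)^{1/2}+E(\kappa w)^{1/2}\le E(w)^{1/2}+\|\kappa w\|_2 .\qedhere
\]
\end{proof}

\section{Almost invariant sets as harmonic functions}\label{sec_harm}

In this section $\Gamma$ is a tame irreducible lattice, and $A$ is a non-trivial almost invariant subset over $H$. Our goal is the following result.

\begin{thm}\label{thm_harm}
There exist a non-constant, continuous, $H$-invariant function $f:G\to\R$ and a number $\Lambda>0$ such that:
\begin{enumerate}
\item $f(g_1,\dots,g_n)=f_1(g_1)+\dots+f_n(g_n)$, with $P_if_i=f_i$;
\item $|f(gs)-f(g)|\le\Lambda$ for all $g\in G$ and $s\in\supp\mu$;
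\item the function $c(g)=\int\big(f(gs)-f(g)\big)^2d\mu(s)$ satisfies, for every compact interval $I$,
\begin{equation}\label{eq_slab}
\int_{\{x\in\Omega\,\mid\, f(x)\in I\}}c\ \le\ 2|I|+4\Lambda .
\end{equation}
\end{enumerate}
\end{thm}

In Subsection \ref{sec_smooth} we smooth the characteristic function of $A$ and normalize the resulting functions $f_\eps$. In Subsection \ref{sec_limit} we show that they accumulate on a non-constant function $f$, and in Subsection \ref{sec_sep} that $f$ splits as a sum. The letter $C$ stands for various constants which do not depend on $\eps$.

\subsection{Smoothing the cut}\label{sec_smooth}

Choose a $\Gamma$-equivariant Borel map $g\mapsto\gamma_g$ from $G$ to $\Gamma$ with $d(\gamma_g,g)=\rho(g)$. Then $D=\{g\mid\gamma_g=1\}$ is a fundamental domain for $\Gamma$, and $\Omega$ is identified with $X\times D$. Define $u:\Omega\to\{0,1\}$ by setting $u(g)=1$ if and only if $\gamma_g\in A$. Both level sets of $u$ have infinite measure.

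For $g\in D$ and $s\in G$ we have $d(1,\gamma_{gs})\le2\rho(g)+2d(1,s)$. As $\Gamma$ is undistorted, \eqref{eq_comm} gives
\begin{equation}\label{eq_cut}
\#\{x\in X\mid u(xgs)\ne u(xg)\}\le C\big(1+\rho(g)+d(1,s)\big).
\end{equation}
Hence $su-u\in L^2(\Omega)$, with norm bounded on compact sets of $G$. In particular $E(u)<\infty$.

For $\eps>0$, consider the functional
\[
Q_\eps(v)=E(v)+\eps\|\kappa(v-u)\|_2^2
\]
on the affine space $u+L^2(\Omega)$. Its quadratic part is coercive by Lemma \ref{lem_thick}, so it has a unique minimizer $v=v_\eps$. Truncating $v$ at $0$ and $1$ does not increase $Q_\eps$, so $0\le v\le1$. The Euler--Lagrange equation is
\begin{equation}\label{eq_EL}
\Delta v=\eps\kappa(u-v).
\end{equation}
Since $\mu$ has a density, $Pv$ is continuous and is not affected by changing $v$ on a null set. We choose the representative $v=(Pv+\eps\kappa u)/(1+\eps\kappa)$, for which \eqref{eq_EL} holds everywhere.

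Define the \emph{flux} of $v_\eps$ through the cut as $\Phi_\eps=E(v_\eps,u)$. Pairing \eqref{eq_EL} with $v-u$ shows that
\begin{equation}\label{eq_Phi}
\Phi_\eps=Q_\eps(v_\eps).
\end{equation}
This number is positive. Otherwise $v_\eps$ would be constant and equal to $u$ on $\{\kappa=1\}$, where $u$ takes both values on sets of positive measure. We can therefore define
\[
f_\eps=v_\eps/\Phi_\eps,\qquad\text{so that}\qquad E(f_\eps,u)=1 .
\]

\begin{lem}\label{lem_small}
As $\eps\to0$, both $\|\Delta f_\eps\|_\infty$ and $\|\Delta f_\eps\|_2$ tend to $0$.
\end{lem}

\begin{proof}
By \eqref{eq_EL} and \eqref{eq_Phi},
\[
\|\Delta f_\eps\|_\infty\le\frac\eps{\Phi_\eps},\qquad
\|\Delta f_\eps\|_2^2=\frac{\eps^2\|\kappa(v_\eps-u)\|_2^2}{\Phi_\eps^2}\le\frac\eps{\Phi_\eps}.
\]
So it is enough to prove that $\Phi_\eps/\eps\to\infty$.

Suppose that $\Phi_\eps\le C\eps$ along a sequence tending to $0$, and put $w_\eps=v_\eps-u$. By \eqref{eq_Phi}, we have $E(v_\eps)\to0$, and $\|\kappa w_\eps\|_2$ is bounded. Then $E(w_\eps)$ is bounded too, so $w_\eps$ is bounded in $L^2(\Omega)$ by Lemma \ref{lem_thick}. Let $w$ be a weak limit point. The function $w\mapsto E(u+w)$ is convex and continuous, hence weakly lower semicontinuous, so $E(u+w)=0$. Thus $u$ differs from a constant by an element of $L^2(\Omega)$. This is impossible, as both level sets of $u$ have infinite measure.
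\end{proof}

The next lemma says that the flux of $f_\eps$ through any level is at most $1$. This is where we use the fact that $u$ takes only two values. For a compact interval $I$, let $T_I:\R\to I$ be the nearest point projection. Note that the integrand defining $E(\varphi,T_I\circ\varphi)$ is non-negative.

\begin{lem}\label{lem_flux}
For every compact interval $I$, one has $E(f_\eps,T_I\circ f_\eps)\le|I|$.
\end{lem}

\begin{proof}
Put $T(t)=T_I(t/\Phi_\eps)$. This function is Lipschitz and non-decreasing, and $a=T(1)-T(0)$ is at most $|I|$. We have $T\circ u=T(0)+au$, and $\psi=T\circ v-T\circ u$ lies in $L^2(\Omega)$. Pairing \eqref{eq_EL} with $\psi$ gives
\[
E(v,T\circ v)-a\,\Phi_\eps=\eps\int_\Omega\kappa\,(u-v)(T\circ v-T\circ u)\le0 .
\]
Now divide by $\Phi_\eps$.
\end{proof}

\subsection{Passing to the limit}\label{sec_limit}

From now on $\eps$ is so small that $\|\Delta f_\eps\|_\infty\le1$.

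\begin{lem}\label{lem_local}
Let $Z\subset G$ be compact. There is a constant $C_Z$ such that
\[
|f_\eps(\gamma z)-f_\eps(\gamma)|\le C_Z\qquad\text{for all }\gamma\in\Gamma,\ z\in Z\text{ and all }\eps .
\]
Moreover, the functions $Pf_\eps$ are equicontinuous on $Z$.
\end{lem}

\begin{proof}
Fix $h\in G$, and consider the sets $W=\gamma hV$ for $\gamma\in\Gamma$. The fibres of the map $W\to\Omega$ have at most $k=|\Gamma\cap hV^2h\m|$ elements. Let $a>0$ be a lower bound for the density of $\mu$ on $V^2$, and let $m$ be a median of $f_\eps$ on $W$.

We apply Lemma \ref{lem_flux} with $I=[m,m+\delta]$. In the integral we keep only the pairs $(x,xs)\in W\times W$ with $f_\eps(x)\le m$ and $f_\eps(xs)\ge m+\delta$. This gives
\[
2\delta\ \ge\ \frac ak\cdot\frac{\operatorname{vol}(V)}2\cdot\delta\int_{W\cap\{f_\eps\ge m+\delta\}}(f_\eps-m).
\]
Divide by $\delta$, let $\delta\to0$, and argue symmetrically below $m$. We find that $\int_W|f_\eps-m|$ is bounded independently of $\gamma$ and $\eps$.

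As $V$ generates $G$, any compact set $Z'$ is covered by a finite family of translates $h_jV$ which includes $V$ and whose intersection graph is connected. When two of these open sets meet, the medians of $f_\eps$ on their translates by $\gamma$ differ by a bounded amount. If $m_\gamma$ denotes a median on $\gamma V$, it follows that $\int_{\gamma Z'}|f_\eps-m_\gamma|$ is bounded independently of $\gamma$ and $\eps$.

Take $Z'=(Z\cup\{1\})\supp\mu$. The density of $\mu$ is bounded and uniformly continuous, so the functions $z\mapsto Pf_\eps(\gamma z)-m_\gamma$ are uniformly bounded and equicontinuous on $Z\cup\{1\}$. We conclude by writing $f_\eps=Pf_\eps+\Delta f_\eps$.
\end{proof}

By Lemmas \ref{lem_small} and \ref{lem_local} and Ascoli's theorem, there is a sequence $\eps\to0$ along which $f_\eps-f_\eps(1)$ converges uniformly on compact sets. The limit $f$ is continuous and $H$-invariant. It satisfies the inequality of Lemma \ref{lem_local} and, by Fatou's lemma, that of Lemma \ref{lem_flux}.

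\begin{lem}\label{lem_nonconst}
The function $f$ is not constant.
\end{lem}

\begin{proof}
We show that the equality $E(f_\eps,u)=1$ passes to the limit. If $\Gamma$ is cocompact this is clear, because the integrand is supported in a fixed compact set. In general we use dominated convergence.

By Lemma \ref{lem_local}, the functions $f_\eps$ are uniformly Lipschitz on $\Gamma$ for its word metric. Since $\Gamma$ is undistorted, the same is true for the metric $d$.

Let $g$ be a point with $R(g)<\infty$. The function $f_\eps$ is bounded, and it is harmonic outside $\Gamma K$ by \eqref{eq_EL}. So $f_\eps(g)$ is the expected value of $f_\eps$ at the point $gs_1\cdots s_\tau$. Write this point as $\gamma'k$ with $\gamma'\in\Gamma$ and $k\in K$. Then $d(\gamma_g,\gamma')\le\rho(g)+\tau+1$. Taking expectations and using $\rho\le R+1$, we obtain
\[
|f_\eps(g)-f_\eps(\gamma_g)|\le C\big(1+R(g)\big).
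\]
For $s\in\supp\mu$ we have $d(\gamma_g,\gamma_{gs})\le\rho(g)+1+\rho(gs)$, so
\[
|f_\eps(gs)-f_\eps(g)|\le C\big(1+R(g)+R(gs)\big).
\]
By \eqref{eq_cut}, the integral of the right-hand side over $\{(x,s)\in\Omega\times G\mid u(xs)\ne u(x)\}$ is at most
\[
C\int_D\int_G\big(1+R(g)+R(gs)\big)\big(1+\rho(g)\big)\,d\mu(s)\,dg .
\]
This is finite by Lemma \ref{lem_thick} and the Cauchy--Schwarz inequality. Therefore $E(f,u)=1$.
\end{proof}

\subsection{Separating the variables}\label{sec_sep}

Fix $i$, and write $G=G_i\times G'$, $\mu=\mu_i\otimes\mu'$ and $P=P_iP'$. For every $s\in G$, the function $(s-1)f_\eps$ lies in $L^2(\Omega)$, with norm bounded on compact sets of $G$ when $\eps$ is fixed.

\begin{lem}\label{lem_bochner}
One has $\|(1-P_i)f_\eps\|_2\le\|\Delta f_\eps\|_2$ and
\[
\int_{G_i}\int_{G'}\|(s-1)(t-1)f_\eps\|_2^2\,d\mu'(t)\,d\mu_i(s)\le4\|\Delta f_\eps\|_2^2 .
\]
\end{lem}

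\begin{proof}
The functions $a=(1-P_i)f_\eps$ and $a'=(1-P')f_\eps$ belong to $L^2(\Omega)$, and
\[
(1-P)a=(1-P_i)\Delta f_\eps .
\]
The operators $1-P_i$ and $1-P$ commute and satisfy $0\le1-P_i\le1-P$. The second one is injective, because $\Omega$ has infinite measure. By the spectral theorem, $\|a\|_2\le\|\Delta f_\eps\|_2$. The same bound holds for $a'$.

For $t\in G'$, put $b(t)=(t-1)f_\eps$. As $t$ commutes with $P_i$,
\[
\int\|(s-1)b(t)\|_2^2\,d\mu_i(s)=2\langle(1-P_i)b(t),b(t)\rangle=2\langle(t-1)a,b(t)\rangle=2\langle a,(t\m-1)b(t)\rangle .
\]
Now $(t\m-1)b(t)=-b(t)-b(t\m)$, and the integral of this with respect to $\mu'$ is $2a'$. The double integral of the lemma thus equals $4\langle a,a'\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_harm}]
We combine Lemmas \ref{lem_small} and \ref{lem_bochner} with Fatou's lemma and the continuity of $f$. They show that $P_if=f$, and that $(s-1)(t-1)f=0$ for $s\in V_i$ and $t\in\prod_{j\ne i}V_j$. For such $t$ the function $(t-1)f$ is therefore $G_i$-invariant. Consequently $(s-1)f$ is $G'$-invariant for every $s\in G_i$. This holds for all $i$, and $f(1)=0$, so $f$ is the sum of its restrictions $f_i$ to the factors. Assertion 1 is proved.

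For $s\in\supp\mu_i$ and $\gamma\in\Gamma$, the quantity
\[
f_i(p_i(\gamma)s)-f_i(p_i(\gamma))=f(\gamma s)-f(\gamma)
\]
is bounded by Lemma \ref{lem_local}. Since $p_i(\Gamma)$ is dense, the same bound holds with any element of $G_i$ in place of $p_i(\gamma)$. Adding these bounds gives Assertion 2.

Finally, let $I'$ be the closed $\Lambda$-neighbourhood of $I$. If $f(x)\in I$ and $s\in\supp\mu$, then $T_{I'}$ fixes both $f(x)$ and $f(xs)$. The left-hand side of \eqref{eq_slab} is thus at most $2E(f,T_{I'}\circ f)\le2|I'|$.
\end{proof}

\section{Almost invariant sets come from the factors}\label{sec_sub}

We can now state the general result.

\begin{thm}\label{thm_main}
Let $\Gamma$ be a tame irreducible lattice in $G_1\times\dots\times G_n$, and suppose that $\Gamma$ has a non-trivial almost invariant subset over $H$. Let $L_i$ be the closure of $p_i(H)$. Then one of the following holds:
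\begin{enumerate}
\item for some $i$, the group $L_i$ is open in $G_i$, and $H$ has finite index in $\Gamma\cap p_i\m(L_i)$;
\item the Schreier graph $H\bs\Gamma$ has uniformly linear growth and, for at least two values of $i$, the group $L_i$ has finite covolume in $G_i$ and admits a non-trivial continuous homomorphism to $\R$.
\end{enumerate}
\end{thm}

Let $f=\sum f_i$ be given by Theorem \ref{thm_harm}. For $h\in H$ we have
\[
\sum_i\big(f_i(p_i(h)g_i)-f_i(g_i)\big)=0
\]
for all $(g_1,\dots,g_n)$, so each term is independent of $g_i$. By continuity, there are continuous homomorphisms $\chi_i:L_i\to\R$ such that
\[
f_i(lg)=f_i(g)+\chi_i(l)\qquad(l\in L_i,\ g\in G_i),
\]
and $\sum_i\chi_i\circ p_i$ vanishes on $H$.

Put $c_i(g)=\int(f_i(gs)-f_i(g))^2d\mu_i(s)$. This is a continuous $L_i$-invariant function on $G_i$, which vanishes identically only if $f_i$ is constant. The increments of the $f_i$ are independent and have mean zero, so
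\[
c(g_1,\dots,g_n)=c_1(g_1)+\dots+c_n(g_n).
\]
The two alternatives of the theorem are established in the next two subsections. They correspond to $f$ depending on one variable, or on several.

\subsection{One variable}

Assume that only $f_i$ is non-constant. Then $\chi_i=0$. There is a non-empty open $L_i$-invariant set $O\subset G_i$ on which $f_i$ is bounded and $c_i$ is bounded away from $0$. By \eqref{eq_slab}, the set $H\bs p_i\m(O)$ has finite measure.

Pick $g\in O$, and an open neighbourhood $W_i$ of $1$ in $G_i$ with $gW_i^2\subset O$. Put $O'=L_igW_i$. Let $W$ be a neighbourhood of $1$ in $G$ which injects into $\Gamma\bs G$ and satisfies $p_i(W)\subset W_i$. The sets $H\gamma W$ with $p_i(\gamma)\in O'$ lie in $H\bs p_i\m(O)$. They all have the same positive measure, and they are disjoint for distinct cosets $H\gamma$. Therefore $\Gamma\cap p_i\m(O')$ is a finite union of cosets $H\gamma_1,\dots,H\gamma_k$.

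Since $p_i(\Gamma)$ is dense, we have $k\ge1$, and the closed sets $L_ip_i(\gamma_j)$ cover the open set $O'$. One of them has non-empty interior, so $L_i$ is open. Moreover, $(\Gamma\cap p_i\m(L_i))\gamma_1$ projects into $O'$, so it is $H$-finite. This is the first alternative.

\subsection{Several variables}

Assume now that at least two of the $f_i$ are non-constant, and choose one of them. We group all the other factors together, so as to write $G=G_1\times G_2$ and $f=f_1+f_2$, where $f_1$ is the chosen function. Neither $f_1$ nor $f_2$ is constant. The objects $\mu_2,L_2,\chi_2,c_2$ now refer to the new factor $G_2$ and have the same properties as before. Irreducibility will not be used again in this subsection.

Put $L=L_1\times L_2$ and $Y_j=L_j\bs G_j$, and choose Borel sections $\sigma_j:Y_j\to G_j$. The map $(l,y)\mapsto l\sigma_j(y)$ identifies Haar measure on $G_j$ with the product of a left Haar measure on $L_j$ and a $\sigma$-finite measure $m_j$ on $Y_j$. Left Haar measure on $L$ induces a measure $\lambda$ on $H\bs L$.

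The homomorphism $\chi(l_1,l_2)=\chi_1(l_1)+\chi_2(l_2)$ descends to $H\bs L$. Let $\eta$ be the image of $\lambda$ under $\chi$; it is a non-zero measure on $\R$. For $y=(y_1,y_2)$, put $\hat f(y)=f(\sigma_1(y_1),\sigma_2(y_2))$. Inequality \eqref{eq_slab} becomes
\begin{equation}\label{eq_fub}
\int_{Y_1\times Y_2}\big(c_1(y_1)+c_2(y_2)\big)\,\eta\big(I-\hat f(y)\big)\,dm_1\,dm_2\le2|I|+4\Lambda .
\end{equation}

\begin{lem}\label{lem_unimod}
There is a constant $C$ such that $\eta(I)\le C(|I|+1)$ for every interval $I$. The group $L$ is unimodular, and $\eta$ is invariant under translation by $\chi(L)$.
\end{lem}

\begin{proof}
On some set of positive measure in $Y_1\times Y_2$, the function $c_1+c_2$ is bounded away from $0$ and $|\hat f|$ is bounded, say by $r$. Restricting \eqref{eq_fub} to this set, and replacing $I$ by its closed $r$-neighbourhood, gives the first assertion.

Right translation by $l\in L$ multiplies $\lambda$ by a modular factor $\delta(l)$. Hence $\eta(I+k\chi(l))=\delta(l)^k\eta(I)$ for all $k\in\Z$. Choose $I$ with $\eta(I)>0$. The left-hand side is bounded in $k$, so $\delta(l)=1$.
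\end{proof}

Since $L_j$ and $G_j$ are unimodular, $m_j$ is the $G_j$-invariant measure on $Y_j$.

\begin{lem}
The homomorphism $\chi$ is non-trivial.
\end{lem}

\begin{proof}
Suppose that $\chi=0$. Then $f_j$ is a function on $Y_j$, and $\eta$ is a Dirac mass of finite weight $\lambda(H\bs L)$. So \eqref{eq_fub} gives
\begin{equation}\label{eq_zero}
\int_{\{f_1(y_1)+f_2(y_2)\in I\}}\big(c_1(y_1)+c_2(y_2)\big)\,dm_1\,dm_2\le C(|I|+1).
\end{equation}
Restrict $y_2$ to a set of positive measure on which $f_2$ is bounded and $c_2$ is bounded away from $0$. As in the previous proof, this yields a constant $C'$ with
\begin{equation}\label{eq_lin}
m_1\big(f_1\m(I)\big)\le C'(|I|+1)
\end{equation}
for all $I$.

For $t\in\R$, consider the flux of $f_1$ through the level $t$:
\[
\Psi(t)=\iint_{\{f_1(y)\le t<f_1(ys)\}}\big(f_1(ys)-f_1(y)\big)\,d\mu_1(s)\,dm_1(y).
\]
The increments of $f_1$ are at most $\Lambda$, so only points $y$ of $Z_t=f_1\m([t-\Lambda,t])$ contribute. Thus $\Psi(t)$ is finite by \eqref{eq_lin}.

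We claim that $\Psi$ is constant. Given $t<t'$, integrate the identity $P_1f_1-f_1=0$ over the set $\{t<f_1\le t'\}$, which has finite measure. The measure on pairs $(y,ys)$ is symmetric, so the pairs with both points in this set cancel, and what remains is $\Psi(t')-\Psi(t)$. This proves the claim. The constant value $\Psi$ is positive, because $f_1$ is continuous and non-constant.

By the Cauchy--Schwarz inequality, $\Psi^2\le m_1(Z_t)\int_{Z_t}c_1$. In view of \eqref{eq_lin}, there is $a>0$ such that $\int_{Z_t}c_1\ge a$ for every $t$. Now take $I=[-\Lambda,0]$ in \eqref{eq_zero}. For each $y_2$, the integral over $y_1$ is at least $a$, so $m_2(Y_2)<\infty$.

By symmetry $m_1(Y_1)<\infty$. Since $\lambda(H\bs L)<\infty$, the space $\Omega$ has finite measure. This is a contradiction, because $H$ has infinite index in $\Gamma$.
\end{proof}

If $\chi_1$ were trivial, then $\chi_2$ would vanish on the dense subgroup $p_2(H)$ of $L_2$, and $\chi$ would be trivial. So $\chi_1\ne0$.

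By Lemma \ref{lem_unimod}, the measure $\eta$ is invariant under a non-zero translation. It is therefore bounded away from $0$ on all closed intervals of some fixed length. Then \eqref{eq_fub} shows that $c_1+c_2$ is integrable on $Y_1\times Y_2$. Neither $c_1$ nor $c_2$ vanishes identically, so both $Y_1$ and $Y_2$ have finite measure. In particular $L_1$ has finite covolume. This applies to each index $i$ for which $f_i$ is non-constant.

It remains to bound the growth of $X$. The subset $\{f\in I\}$ of $\Omega$ has measure $\int\eta(I-\hat f)\,dm_1\,dm_2$, which is at most $C(|I|+1)$ for a suitable $C$. Let $W\subset V$ be a neighbourhood of $1$ which injects into $\Gamma\bs G$. The sets $xW$, for $x\in X$, are disjoint and have the same positive measure, and $f$ differs from $f(x)$ by at most $\Lambda$ on $xW$. Hence, after increasing $C$,
\[
\#\{x\in X\mid f(x)\in I\}\le C(|I|+1).
\]
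As $f$ is Lipschitz on the Schreier graph, this graph has uniformly linear growth. The proof of Theorem \ref{thm_main} is complete.

\begin{rem*}
We do not know whether the second alternative forces a finite index subgroup of $\Gamma$ to map onto $\Z$.
\end{rem*}

\subsection{Pulling back from a factor}

Let $L$ be an open subgroup of $G_i$. We say that $B\subset G_i$ is \emph{almost invariant over $L$} if $LB=B$, if $BU=B$ for some open subgroup $U$, and if $B+Bg$ is a finite union of cosets $Lg'$ for every $g\in G_i$.

The identity component $G_i^\circ$ lies in every open subgroup. By van Dantzig's theorem, there is an open subgroup $U$ with $U/G_i^\circ$ compact.

\begin{prop}\label{prop_pull}
Assume that $\Gamma$ is cocompact, and that the first alternative of Theorem \ref{thm_main} holds for the index $i$. Let $U\subset G_i$ be any open subgroup with $U/G_i^\circ$ compact.

Then every almost invariant subset $A$ over $H$ is equivalent to $\Gamma\cap p_i\m(B)$, where $B\subset G_i$ is almost invariant over $L_i$ and $BU=B$.
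\end{prop}

\begin{proof}
The natural map $\pi:X\to L_i\bs G_i$ is onto, and its fibres have the same finite cardinality. The orbits of $U$ on $L_i\bs G_i$ are finite. The group $\Gamma_U=\Gamma\cap p_i\m(U)$ therefore has finite orbits on $X$.

This group is a cocompact lattice in the compactly generated group $p_i\m(U)$, so it is finitely generated. Since $A+A\gamma$ is finite for each generator $\gamma$, all but finitely many $\Gamma_U$-orbits lie in $A$ or in its complement. After a finite modification, we may assume that $A$ is $\Gamma_U$-invariant.

Because $p_i(H)$ is dense in $L_i$ and $U$ is open, we have $L_ip_i(\gamma)U=p_i(H\gamma)U$ for all $\gamma\in\Gamma$. The elements of $\Gamma$ projecting into this set are exactly those of $H\gamma\Gamma_U$. So each $\Gamma_U$-orbit in $X$ is the full preimage of a $U$-orbit, and $A=\pi\m(B)$ with $B$ invariant under $U$. The set $B+Bg$ is finite in $L_i\bs G_i$ for $g\in p_i(\Gamma)$, hence for every $g$ in $Up_i(\Gamma)=G_i$.
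\end{proof}

\begin{cor}\label{cor_cube}
Let $\Gamma$ be a cocompact irreducible lattice in $G_1\times\dots\times G_n$, with no subgroup as in the second alternative of Theorem \ref{thm_main}. Let $\Gamma$ act on a CAT(0) cube complex of any dimension, with combinatorial distance $d_1$, and let $o$ be a vertex.

Then there are right $G_i$-sets $Z_i$ with open stabilizers, and subsets $B_i\subset Z_i$ with open stabilizers, such that $B_i+B_ig$ is finite for all $g\in G_i$ and
\[
2\,d_1(o,\gamma o)=\sum_{i=1}^n|B_i+B_i\,p_i(\gamma)|+O(1).
\]
\end{cor}

\begin{proof}
Let $\Gamma$ act on the right on the set of half-spaces, and let $A$ be the set of those containing $o$. Then $|A+A\gamma|=2d_1(o,\gamma o)$. Since $\Gamma$ is finitely generated, the trace of $A$ is invariant on all but finitely many orbits. An orbit on which this trace is finite or cofinite contributes a bounded amount.

On any other orbit, Theorem \ref{thm_main} and Proposition \ref{prop_pull} apply. Up to a finite set, the trace of $A$ is the preimage of a set $B$ under a $k$-to-one map onto some $L_i\bs G_i$. For each such orbit, we put $k$ copies of $(L_i\bs G_i,B)$ into $(Z_i,B_i)$.
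\end{proof}

\section{Lattices in Lie groups and in products of trees}\label{sec_app}

For the groups considered in this section, the second alternative of Theorem \ref{thm_main} is ruled out by the following observation.

\begin{lem}\label{lem_free}
Let $\Gamma$ be irreducible, and suppose that $H\bs\Gamma$ has uniformly linear growth. Let $F\subset\Gamma$ be a free group of rank $2$, and let $i$ be any index. Then some non-trivial element of $F$ fixes pointwise a non-empty open subset of $L_i\bs G_i$.
\end{lem}

\begin{proof}
The group $F$ has exponential growth. So there is $r$ such that, for every $x\in X$, the map $\gamma\mapsto x\gamma$ is not injective on the ball of radius $r$ in $F$. Each $x$ is thus fixed by an element of a finite set $\Sigma\subset F\setminus\{1\}$ which does not depend on $x$.

The image of $X$ in $L_i\bs G_i$ is dense, and the fixed sets of the elements of $\Sigma$ are closed. These finitely many sets therefore cover $L_i\bs G_i$, and one of them has non-empty interior.
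\end{proof}

\begin{thm}\label{thm_lie}
Let $G$ be a connected semisimple Lie group with finite centre, no compact factor, and real rank at least $2$. Then every irreducible lattice of $G$ has property FW.
\end{thm}

\begin{proof}
Dividing by a finite central subgroup replaces each Schreier graph by a quasi-isometric one. We may therefore assume that $G$ has trivial centre, so that $G=G_1\times\dots\times G_n$ with $G_i$ simple. If $n=1$, the lattice $\Gamma$ has property (T), hence property FW \cite{NR98}. If $n\ge2$, then $\Gamma$ is irreducible in our sense, and it is tame (Subsection \ref{sec_lat}).

Suppose that there is a non-trivial almost invariant set over $H$, and apply Theorem \ref{thm_main}. The connected group $G_i$ has no proper open subgroup. In the first alternative $H$ would thus have finite index in $\Gamma$, which is absurd.

In the second alternative, some $L_i$ has a non-trivial homomorphism to $\R$, so $L_i\ne G_i$. Being simple, $G_i$ acts faithfully on the connected analytic manifold $L_i\bs G_i$. No non-trivial element of $G_i$ can then fix a non-empty open set. On the other hand $p_i(\Gamma)$ is dense, so it is not virtually solvable. By the Tits alternative, $\Gamma$ contains a free group of rank $2$ on which $p_i$ is injective. This contradicts Lemma \ref{lem_free}.
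\end{proof}

\begin{thm}\label{thm_tree}
For $i=1,\dots,n$, let $T_i$ be a locally finite tree with all valences at least $3$. Let $G_i\subset\Aut(T_i)$ be a closed, topologically simple subgroup acting cocompactly on $T_i$ and $2$-transitively on $\partial T_i$. Let $\Gamma$ be a cocompact irreducible lattice in $G_1\times\dots\times G_n$.

Then every non-trivial almost invariant subset of $\Gamma$, over any subgroup, is based on one of the trees $T_i$.
\end{thm}

\begin{proof}
The groups $G_i$ have the Howe--Moore property \cite[Section 4]{BM}. We use the following consequence: if a unitary representation of $G_i$ has no non-zero invariant vector, then no non-zero vector is fixed by a closed non-compact subgroup. Let $A$ be a non-trivial almost invariant set over $H$.

$\bullet$ We first exclude the second alternative of Theorem \ref{thm_main}. If it holds, some $Y=L_i\bs G_i$ carries an invariant probability measure $m$. It has more than one point, because $L_i$ maps non-trivially to $\R$ and $G_i$ does not.

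The dense subgroup $p_i(\Gamma)$ acts cocompactly on $T_i$, with no invariant end or pair of ends. By ping-pong, $\Gamma$ contains a free group $F$ of rank $2$ whose non-trivial elements are hyperbolic in $T_i$. By Lemma \ref{lem_free}, one of these elements $\gamma$ fixes pointwise a non-empty open set $O\subset Y$. Shrinking $O$, we may assume that $0<m(O)<1$. Then $\mathbf 1_O-m(O)$ is a non-zero vector of $L^2_0(Y)$. It is fixed by the closed non-compact group generated by $p_i(\gamma)$, a contradiction.

$\bullet$ So the first alternative holds for some $i$. We show that $L_i$ is compact. It fixes a non-zero vector in $\ell^2(L_i\bs G_i)$. If it is not compact, this representation has an invariant vector, so $L_i$ has finite index in $G_i$. Then $H$ has finite index in $\Gamma$, which is absurd.

Let $o$ be a vertex of $T_i$, and $U$ its stabilizer in $G_i$. The compact open subgroups $L_i$ and $U$ are commensurable, so $H$ is commensurable with the stabilizer of $o$ in $\Gamma$.

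$\bullet$ Proposition \ref{prop_pull} provides a set $B$ with $BU=B$. We can write it as $B=\{g\mid go\in S_0\}$, where $S_0$ is a subset of the orbit $G_io$. Each set $B+Bg$ is compact.

Given $r$, choose $g_1,\dots,g_k$ such that the $g_jo$ are the points of the orbit within distance $r$ of $o$. Suppose that $ho$ and $h'o$ are at distance at most $r$, and that exactly one of them lies in $S_0$. Then $h'o=hg_jo$ for some $j$, and $h\in B+Bg_j\m$. So there are only finitely many such pairs of vertices.

Take $r$ larger than $1$ plus twice the covering radius of the orbit. It follows that $S_0$ either contains or avoids the trace of $G_io$ on each component of the complement of a large ball of $T_i$. Up to finitely many vertices, $S_0$ is thus the trace of a finite union $S$ of half-trees. The set of $\gamma\in\Gamma$ sending $o$ into a given finite set is $H$-finite. Therefore $A$ is equivalent to $\{\gamma\mid\gamma o\in S\}$.
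\end{proof}

\end{document}
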